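# Nash Welfare Is the Threshold: The Communication Complexity of Fair Allocation with Subadditive Valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the allocation of $m$ indivisible items to $n$ agents with subadditive valuations, where the goal is to maximize a power mean of the agents' values. For weighted Nash social welfare and for the max-min (Santa Claus) objective, polynomially many demand queries were recently shown to yield only a $\tilde\Theta(\sqrt n)$-approximation. This leaves open whether a constant factor can be achieved with queries of some other kind. We settle this question for both objectives, with opposite answers.

On the positive side, we give a constant-factor approximation for weighted Nash social welfare, with arbitrary weights, that uses polynomial communication. The best previous ratio was $O(\sqrt n)$. On the negative side, we show that for max-min welfare with XOS valuations, every constant-factor approximation requires $2^{n^{\Omega(1)}}$ bits, and polynomial communication cannot achieve an $n^{o(1)}$-approximation. The same holds for the $p$-mean for every $p<0$. Thus, for fixed $p\le 1$, polynomial communication suffices for a constant factor if and only if $p\ge0$.

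## 1 Introduction

Power means are a standard way to trade efficiency against fairness. As the exponent $p$ decreases, the $p$-mean of the agents' values moves from utilitarian welfare ($p=1$), through Nash social welfare ($p=0$), to max-min welfare ($p=-\infty$). Weights let agents have unequal entitlements.

Subadditive valuations have no short description, so an algorithm must ask the agents questions. With demand queries, constant-factor approximations are known for utilitarian welfare [Fei09] and for Nash welfare with equal weights [DLRV24]. Weighted Nash welfare and max-min welfare behave differently. For both, Chen, Feng, Hu, Li and Zhang [CFH+26] recently gave an $O(\sqrt n)$-approximation. They also proved that polynomially many value, demand and XOS queries cannot beat $\Omega(\sqrt{n/\log n})$.

That lower bound concerns these particular queries. In its hard instances, an agent knows a hidden bundle that she could simply announce. Two questions therefore remain:

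1. Does any polynomial amount of communication give a constant-factor approximation for weighted Nash welfare?
2. Does it do so for max-min welfare, or for any power mean below Nash welfare?

**The Communication Model.** We answer both questions in the model of [NS06]. Each agent knows only her own valuation, the agents write messages on a public blackboard, and we count the bits written. Local computation is free. This model captures every type of query that is addressed to one agent and has a short answer.

### 1.1 Our Results

Table 1 summarizes the picture.

| Objective | Demand queries | Polynomial communication |
|---|---|---|
| fixed $p\in(0,1]$ | $O(1)$ [Fei09] | $O(1)$ |
| Nash, equal weights | $O(1)$ [DLRV24] | $O(1)$ |
| Nash, arbitrary weights | $\tilde\Theta(\sqrt n)$ [CFH+26] | $O(1)$ (Thm 3.1) ★ |
| fixed $p\in(-\infty,0)$, equal weights | $O(n)$ [BBKS20] | no $n^{o(1)}$ (Thm 4.1) ★ |
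| max-min | $\tilde\Theta(\sqrt n)$ [CFH+26] | no $n^{o(1)}$ (Thm 4.1) ★ |

*Table 1: Approximation ratios for subadditive valuations. Stars mark new results.*

**Weighted Nash Welfare.** The answer to the first question is yes.

**Main Theorem 1** (Constant Approximation for Weighted Nash Welfare; Theorem 3.1). *For subadditive valuations and arbitrary weights, a randomized protocol with polynomial communication approximates the optimal Nash social welfare within an absolute constant.*

To our knowledge, no ratio of $o(\sqrt n)$ was known under any oracle, even for XOS valuations. Combined with [CFH+26], the theorem shows that restricting a protocol to demand queries costs a factor of $\tilde\Theta(\sqrt n)$ on this problem.

**Below Nash Welfare.** The answer to the second question is no.

**Main Theorem 2** (No Subpolynomial Approximation below Nash Welfare; Theorem 4.1). *Fix $p\in[-\infty,0)$. For XOS valuations, equal weights and $m\le n^2$ items, a constant-factor approximation of the $p$-mean welfare requires $2^{n^{\Omega(1)}}$ bits. An $n^{o(1)}$-approximation requires $n^{\omega(1)}$ bits.*

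The strongest earlier communication barrier we know of for max-min welfare is a factor of $2$, which comes from the construction of [EFN+19]. The theorem also separates XOS from submodular valuations. For submodular valuations, a polylogarithmic max-min approximation is possible in quasi-polynomial time [BMR25]. For XOS valuations, Theorem 4.1 shows that it needs $2^{n^{\Omega(1/\log\log n)}}$ bits.

For $p\in(0,1]$ the functions $w_iv_i^p$ are subadditive, so the algorithm of [Fei09] applied to them gives a $2^{O(1/p)}$-approximation. We obtain a dichotomy.

**Corollary.** *For fixed $p\in[-\infty,1]$, weighted $p$-mean welfare with subadditive valuations has a constant-factor approximation with polynomial communication if and only if $p\ge0$.*

**Limitations.** Our protocol uses exponential local computation, and its constant is very large. For $p<0$, we do not determine whether polynomial communication achieves a ratio of $n^\varepsilon$ for every fixed $\varepsilon>0$.

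### 1.2 Our Techniques

**Queries That See the Other Agents.** To see why demand queries fall short, we recall an observation of Feldman, Gal-Tzur, Ponitka and Schlesinger [FGPS26] from contract design: demand queries are *agent-agnostic*. Such a query sees a price for each element, but not which agent stands behind the element. They use this in two ways. Their algorithm builds a constraint on agents into the query, and their lower bound hides a special set of agents.

The same issue arises in fair allocation. Taking a bundle displaces agents who rely on its items, and these agents must be served elsewhere. The cost of doing so is not a sum of item prices. Our protocol builds this cost into the query. Our lower bound loosely resembles theirs: it hides the set of agents that can safely be displaced, in such a way that no single agent can recognize it.

**Constant Approximation.** Each agent holds one matched item and a reserve bundle that guarantees her a *floor* value. Agents raise their floors by bidding in an assignment market in which everyone must remain matched. The market has two copies of each item and two matching slots for each agent. Doubling gives winning thresholds that are valid for a whole bundle at once and still have a small sum.

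We then merge the market's outcome with the current solution along alternating paths. Each merge halves the old reserves, so floors are built with redundancy, which is used up over $O(\log m)$ stages.

**Hardness.** One agent wants the private items of a set of agents indexed by a label $z$. If these agents like the fallback bundles indexed by the same label, they can all be served, because those bundles are disjoint. Fallback bundles indexed by any other labels fall almost entirely into one small set of items, even if each agent uses a different label. Finding a common label is set disjointness.

### 1.3 Related Work

**Nash Welfare.** Constant factors for arbitrary weights are known for additive [FL24] and submodular [FHLZ25] valuations. Handling each agent's best item through a matching is standard in this literature [GHV21, FHLZ25]. Our repeated halving is related to the geometrically decreasing shares of [DLRV24, CFH+26].

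**Max-Min Welfare.** Additive and submodular valuations admit $m^\varepsilon$-approximations [CCK09, BMR25]. Agents who need either a private item or many small ones are a familiar gadget [BS06, CCK09]. Reductions from disjointness to allocation problems go back to [Nis02].

**Item Bidding and Query Models.** The idea of bidding an independent sample of the opposing prices is due to Feldman, Fu, Gravin and Lucier [FFGL13]. We combine it with Blackwell approachability, implemented through no-regret learning as in [ABH11]. Nisan and Segal [NS05] separated demand queries from general communication on a specially constructed class of valuations.

## 2 Model and Preliminaries

### 2.1 The Allocation Setting

There are $n$ agents and a set $M$ of $m$ items. Agent $i$ has a monotone valuation $v_i$ with $v_i(\emptyset)=0$, whose values are integers of at most $\beta$ bits. A valuation is *subadditive* if $v_i(S\cup T)\le v_i(S)+v_i(T)$. It is *XOS* if it is a maximum of nonnegative additive functions. Every XOS valuation is subadditive.

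An allocation $A$ consists of disjoint bundles $A_1,\dots,A_n$. Given public weights $w_i>0$ with sum $1$, its $p$-mean welfare is $(\sum_iw_iv_i(A_i)^p)^{1/p}$. For $p=0$ this means $\mathrm{NSW}(A)=\prod_iv_i(A_i)^{w_i}$, and for $p=-\infty$ it means $\min_iv_i(A_i)$. For $p\le0$, the welfare is zero if some agent has value zero.

A randomized protocol is an *$\alpha$-approximation* if, with probability at least $2/3$, the allocation determined by its transcript has welfare at least $\mathrm{OPT}/\alpha$.

**Notation.** We write $\log$ for the base-2 logarithm. Let $\mathrm{top}_i(S)=\max_{j\in S}v_i(j)$, with $\mathrm{top}_i(\emptyset)=0$. Let $\mu_i^K(S)$ be the largest $x$ such that $S$ can be partitioned into $K$ possibly empty parts, each worth at least $x$ to agent $i$.

### 2.2 Toolbox

**Lemma 2.1** (Splitting; folklore). *If $v_i$ is subadditive, then $\mu_i^K(S)\ge v_i(S)/K-\mathrm{top}_i(S)$.*

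*Proof.* Let $x$ be the right-hand side, and assume $x>0$. Remove an inclusion-minimal subset of value at least $x$, and do this $K-1$ times. Each removed set is worth less than $x+\mathrm{top}_i(S)=v_i(S)/K$. Hence the remainder is always worth at least $v_i(S)/K\ge x$. ∎

**Lemma 2.2** (Substitutes and Complements [Sha62]). *In a bipartite graph with nonnegative edge weights, let $\mathrm{val}(U)$ be the maximum weight of a matching within the vertex set $U$. For $x\notin U$, consider the marginal value $\mathrm{val}(U+x)-\mathrm{val}(U)$. It weakly decreases when another vertex from the side of $x$ is added to $U$. It weakly increases when a vertex from the opposite side is added.*

**Lemma 2.3** (Multiplicative Weights [CL06, Theorem 2.2]). *Given $N$ experts and $R$ rounds, there is a rule that chooses a distribution $\lambda^s$ over experts from the losses $g^1,\dots,g^{s-1}\in[0,4]^N$ such that, for every loss sequence and every expert $Q$,*
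$$\frac1R\sum_s\langle\lambda^s,g^s\rangle\le\frac1R\sum_sg^s_Q+4\sqrt{\frac{\ln N}{2R}}.$$

**Lemma 2.4** (Disjointness [KS92, Raz92]). *Two parties holding subsets of an $N$-element set need $\Omega(N)$ bits to decide, with probability at least $2/3$, whether their subsets intersect.*

## 3 Constant-Factor Approximation of Weighted Nash Welfare

**Theorem 3.1.** *For subadditive valuations and arbitrary weights, there is a randomized protocol that uses $O(nm^2\log^2m+nm\beta)$ bits and, whenever $\mathrm{OPT}>0$, returns an allocation $A$ with*
$$\mathbb E[\log\mathrm{NSW}(A)]\ge\log\mathrm{OPT}-38.$$

By Markov's inequality, the best of a constant number of independent runs is a $2^{39}$-approximation.

The agents first announce their values for single items. A *matching* is an injection $\pi:[n]\to M$, and $F(\pi)$ denotes the set of items it leaves free. By subadditivity, $\mathrm{OPT}>0$ exactly when some matching gives every agent positive value. We assume this, since otherwise every allocation is optimal.

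For a vector of *floors* $V\in\mathbb R^n_{\ge0}$, define
$$W_V(\pi)=\sum_iw_i\log\max\{V_i,\,v_i(\pi(i))\},\qquad\Psi(V)=\max_\pi W_V(\pi).$$

For the analysis, fix an optimal allocation $O$. Let $o_i=v_i(O_i)$ and $a_i=\mathrm{top}_i(O_i)>0$. Let $\pi^\star(i)\in O_i$ be an item of value $a_i$. Put
$$F^\star=F(\pi^\star),\qquad G(V)=\Psi(V)-W_V(\pi^\star)\ge0.$$

Section 3.1 defines the market, and Section 3.2 shows how the agents bid in it. Section 3.3 merges its outcome into the current solution, and Section 3.4 proves the theorem.

### 3.1 A Market That Accounts for Displaced Agents

Fix public floors $V$. A *bid* of agent $i$ is a vector $b_i\in\mathbb R_{\ge0}^M$ whose entries are multiples of $w_i/m$ and sum to at most $2w_i$. A bid takes $O(m\log m)$ bits.

A bid profile $b$ defines a weighted bipartite graph. One side is the set $\Gamma$ of *goods*, which contains two copies $j^1,j^2$ of each item $j$. The other side has two kinds of *buyers*:

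- Each agent $i$ has two *slots*. If $\max\{V_i,v_i(j)\}>0$, both slots are adjacent to $j^1$ and $j^2$, with weight $L+w_i\log\max\{V_i,v_i(j)\}$.
- Each pair $(i,j)$ with $b_{ij}>0$ is a buyer adjacent to $j^1$ and $j^2$, with weight $b_{ij}$.

We call matchings in this graph *assignments*. Two copies of $\pi^\star$ cover all slots. We can therefore fix $L$ so large that all weights are positive and, for every $b$, every maximum-weight assignment covers all slots. The market selects such an assignment by a fixed rule. Agent $i$ *wins* the set $X_i(b)$ of items $j$ for which the buyer $(i,j)$ is assigned.

**Lemma 3.2** (Market Outcome). *For every $b$ there are matchings $\sigma_1,\sigma_2$ and partitions $X_i(b)=X_{i,1}\sqcup X_{i,2}$ such that, for each $k\in\{1,2\}$, the sets $X_{1,k},\dots,X_{n,k}$ are disjoint subsets of $F(\sigma_k)$. Moreover,*
$$W_V(\sigma_1)+W_V(\sigma_2)\ge2\Psi(V)-2.$$

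*Proof.* The assigned slots form a bipartite multigraph between agents and items. Agents have degree $2$ and items have degree at most $2$. By König's edge-coloring theorem, this multigraph splits into two matchings $\sigma_1,\sigma_2$.

The number of copies of $j$ not assigned to slots equals the number of indices $k$ with $j\in F(\sigma_k)$. So the winners of $j$ can be given distinct such indices, which defines the partitions.

All bids together sum to at most $2$, so the selected assignment has weight at most $2nL+W_V(\sigma_1)+W_V(\sigma_2)+2$. Two copies of the best matching have weight $2nL+2\Psi(V)$. The inequality follows. ∎

For $Y\subseteq\Gamma$, let $\mathrm{val}_b(Y)$ be the maximum weight of an assignment that uses only goods in $Y$. Define $\mathrm{val}_{b_{-i}}$ in the same way after deleting the buyers $(i,j)$ of agent $i$; her slots remain. For $Q\subseteq M$, let $Q^1=\{j^1:j\in Q\}$. The *threshold* of $j\in Q$ is
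$$\theta_j(Q,b_{-i})=\mathrm{val}_{b_{-i}}\big((\Gamma\setminus Q^1)+j^1\big)-\mathrm{val}_{b_{-i}}(\Gamma\setminus Q^1)\ \ge0.$$
This is the harm done by taking a copy of $j$ after taking one copy of every other item of $Q$.

**Lemma 3.3** (Thresholds Suffice). *If $b_i$ is supported on $Q$, and $j\in Q$ satisfies $b_{ij}>\theta_j(Q,b_{-i})$, then $j\in X_i(b)$.*

*Proof.* Let $X=X_i(b)\subseteq Q$, and suppose $j\notin X$. The two copies of an item are interchangeable, so the selected assignment has weight at most
$$\textstyle\sum_{u\in X}b_{iu}+\mathrm{val}_{b_{-i}}(\Gamma\setminus X^1).$$
There is also an assignment of weight
$$\textstyle\sum_{u\in X}b_{iu}+b_{ij}+\mathrm{val}_{b_{-i}}(\Gamma\setminus(X+j)^1).$$
Since $\Gamma\setminus Q^1\subseteq\Gamma\setminus(X+j)^1$, Lemma 2.2 shows that the two $\mathrm{val}$ terms differ by at most $\theta_j(Q,b_{-i})<b_{ij}$. The second assignment is thus heavier, a contradiction. ∎

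**Lemma 3.4** (Thresholds Are Small). *For every $b$ there are numbers $\bar\theta_j(b)\ge0$, for $j\in F^\star$, such that*

1. *$\theta_j(Q,b_{-i})\le\bar\theta_j(b)$ for every agent $i$ and all $j\in Q\subseteq F^\star$, and*
2. *$\sum_{j\in F^\star}\bar\theta_j(b)\le2G(V)+2$.*

*Proof.* Let $Y=\Gamma\setminus(F^\star)^1$ and $\bar\theta_j(b)=\mathrm{val}_b(Y+j^1)-\mathrm{val}_b(Y)$. Passing from $\theta_j(Q,b_{-i})$ to $\bar\theta_j(b)$ removes goods and adds buyers. So (1) follows from Lemma 2.2.

For (2), let $Y_0$ contain both copies of each item matched by $\pi^\star$. Obtain $Y$ from $Y_0$ by adding the goods $j^2$, for $j\in F^\star$, one at a time. When $j^2$ is added, the current set $Z$ contains neither copy of $j$. The gain therefore equals $\mathrm{val}_b(Z+j^1)-\mathrm{val}_b(Z)$. Since $Z\subseteq Y$, this is at least $\bar\theta_j(b)$ by Lemma 2.2. Hence
$$\sum_{j\in F^\star}\bar\theta_j(b)\le\mathrm{val}_b(\Gamma)-\mathrm{val}_b(Y_0)\le\big(2nL+2\Psi(V)+2\big)-\big(2nL+2W_V(\pi^\star)\big),$$
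where the bound on $\mathrm{val}_b(\Gamma)$ comes from the proof of Lemma 3.2. ∎

### 3.2 Bidding for Every Bundle at Once

Fix an integer $K\ge1$, and let
$$\tau_i(Q)=\frac{v_i(Q)}{8K}-\mathrm{top}_i(Q).$$

**Definition 3.5.** Under a profile $b$, agent $i$ *attains* $Q$ if
$$\frac{v_i(X_i(b))}{4K}-\mathrm{top}_i(X_i(b))\ge\tau_i(Q).$$
The set $Q$ is *expensive* for $i$ if $\sum_{j\in Q}\theta_j(Q,b_{-i})>w_i$.

An agent does not know her optimal bundle, so we need a guarantee against all bundles simultaneously.

**Lemma 3.6** (Bidding). *With $O(nm^2\log m)$ bits, the agents can generate a random profile $b$ such that, for every agent $i$ and every $Q\subseteq M$,*
$$\Pr[i\text{ attains }Q]\ge\tfrac5{16}-3\Pr[Q\text{ is expensive for }i].$$

*Proof.* Fix $i$, and let
$$g_Q(b)=\mathbf 1[i\text{ attains }Q]+3\cdot\mathbf 1[Q\text{ is expensive for }i]\in[0,4].$$
We first claim that for every distribution $\nu$ of $b_{-i}$, some independent random bid of agent $i$ gives $\mathbb E[g_Q]\ge3/8$ for all $Q$.

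Let $Q^\circ$ maximize $\tau_i$ among the sets that are expensive with probability at most $1/8$ under $\nu$. The empty set is such a set. For a profile $c$ of the other agents, define a bid $\phi(c)$ as follows. If $Q^\circ$ is expensive under $c$, bid zero. Otherwise, on each $j\in Q^\circ$ bid the smallest multiple of $w_i/m$ strictly above $\theta_j(Q^\circ,c)$, and bid zero elsewhere. The total is at most $2w_i$, so this is a valid bid.

Draw $c,\tilde c$ independently from $\nu$. With probability at least $(7/8)^2$, the set $Q^\circ$ is expensive under neither. In that case, consider any $j\in Q^\circ$. By Lemma 3.3, agent $i$ wins $j$ in the profile $(\phi(\tilde c),c)$ if $\theta_j(Q^\circ,\tilde c)\ge\theta_j(Q^\circ,c)$, and otherwise she wins it in $(\phi(c),\tilde c)$.

The two won sets are thus subsets of $Q^\circ$ that cover it. By subadditivity, one of them is worth at least $v_i(Q^\circ)/2$, and in that profile she attains $Q^\circ$. The two profiles have the same distribution. So by bidding $\phi(\tilde c)$ against $c$, she attains $Q^\circ$ with probability at least $\frac12(7/8)^2>3/8$.

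Whenever she attains $Q^\circ$, she attains every $Q$ with $\tau_i(Q)\le\tau_i(Q^\circ)$. Every other $Q$ is expensive with probability more than $1/8$. This proves the claim.

The sets of bids are finite. By the claim and the minimax theorem, for every distribution $\lambda$ over subsets of $M$, agent $i$ has a random bid with $\mathbb E\langle\lambda,g(b)\rangle\ge3/8$ against every $b_{-i}$.

The protocol runs for $R=2048m$ rounds. Each agent privately runs Lemma 2.3, with one expert for each $Q\subseteq M$ and with losses $g_Q(b^s)$. She can evaluate these losses because the market depends only on public data. In round $s$ she announces a sample of the random bid associated with her current $\lambda^s$, drawn independently of the other bids of that round.

The regret term in Lemma 2.3 is at most $1/16$. Taking expectations gives, for every $Q$,
$$\frac1R\sum_s\mathbb E[g_Q(b^s)]\ge\frac38-\frac1{16}=\frac5{16}.$$
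The output is $b^s$ for a uniformly random round $s$. ∎

### 3.3 Merging the Outcome into the Current Solution

We use a standard exchange property of matchings.

**Lemma 3.7** (Exchange). *Let $\pi,\sigma$ be matchings, and let $F(\pi)=P_1\sqcup P_2$. There are matchings $\rho_1,\rho_2$ and a partition $F(\sigma)=R_1\sqcup R_2$ such that $F(\rho_d)=P_d\sqcup R_d$ for $d\in\{1,2\}$, and $\{\rho_1(i),\rho_2(i)\}=\{\pi(i),\sigma(i)\}$ for every $i$.*

*Proof.* Draw an arc from item $\pi(i)$ to item $\sigma(i)$ for each agent $i$. The components are cycles, possibly loops, and paths, possibly single vertices. The paths start at the items of $F(\sigma)$ and end at the items of $F(\pi)$. Following $\pi$ on a path leaves only its last item free. Following $\sigma$ leaves only its first item free.

On cycles, let $\rho_1$ follow $\pi$ and let $\rho_2$ follow $\sigma$. On a path that ends in $P_d$, let $\rho_d$ follow $\pi$, let $\rho_{3-d}$ follow $\sigma$, and put the first item of the path in $R_{3-d}$. ∎

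A *$K$-state* $(\pi,B,V)$ consists of a matching $\pi$, disjoint reserves $B_1,\dots,B_n\subseteq F(\pi)$, and floors $V_i\le\mu_i^K(B_i)$.

**Algorithm 1** (One stage). *Input:* a public $2K$-state $(\pi,B,V)$.

1. Each agent announces a partition $B_i=B_{i,1}\sqcup B_{i,2}$ with $\mu_i^K(B_{i,d})\ge V_i$ for both $d$. Let $P_1=\bigcup_iB_{i,1}$ and $P_2=F(\pi)\setminus P_1$.
2. Generate $b$ by Lemma 3.6, with floors $V$ and parameter $K$. Obtain $\sigma_k$ and $X_{i,k}$ from Lemma 3.2.
3. Draw $k,d\in\{1,2\}$ uniformly and independently. Apply Lemma 3.7 to $\pi$, $\sigma_k$ and $(P_1,P_2)$.
4. Set $\pi'=\rho_d$ and $B_i'=B_{i,d}\cup(X_{i,k}\cap R_d)$. Each agent announces $V_i'=\mu_i^K(B_i')$.

The output $(\pi',B',V')$ is a $K$-state, and $V'\ge V$ always holds.

To measure how much of the optimum is captured by neither the best items nor the floors, define
$$\ell_i(V)=\max\Big\{0,\ \log\frac{o_i}{\max\{a_i,V_i\}}\Big\},\qquad\ell(V)=\sum_iw_i\ell_i(V).$$
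From the definitions, and since $o_i\le ma_i$,
$$W_V(\pi^\star)\ge\log\mathrm{OPT}-\ell(V)\qquad\text{and}\qquad\ell(0)\le\log m.\tag{1}$$

**Lemma 3.8** (Progress). *Algorithm 1 satisfies*
$$\mathbb E[W_{V'}(\pi')]\ge\tfrac12\big(W_V(\pi)+\Psi(V)-1\big),\tag{2}$$
$$\mathbb E[\ell(V')]\le\tfrac{15}{16}\,\ell(V)+\tfrac1{16}\big(\log K+11+\log(1+G(V))\big).\tag{3}$$

*Proof.* By Lemma 3.7, $W_V(\rho_1)+W_V(\rho_2)=W_V(\pi)+W_V(\sigma_k)$. By Lemma 3.2, the average of $W_V(\sigma_k)$ over $k$ is at least $\Psi(V)-1$. Since $V'\ge V$, inequality (2) follows.

For (3), let $O_i^-=O_i\setminus\{\pi^\star(i)\}$. These sets are disjoint subsets of $F^\star$. Define
$$y_i=\frac1{w_i}\,\mathbb E\sum_{j\in O_i^-}\bar\theta_j(b),\qquad q_i=\lfloor48y_i\rfloor+1.$$
Lemma 3.4 gives $\sum_iw_iy_i\le2G(V)+2$. Therefore
$$\sum_iw_iq_i\le97\,(1+G(V)).\tag{4}$$

Fix $i$. Since $v_i(O_i^-)\ge o_i-a_i$, Lemma 2.1 splits $O_i^-$ into $q_i$ parts, each worth at least $o_i/q_i-2a_i$. Some part $Q$ has $\mathbb E\sum_{j\in Q}\bar\theta_j(b)\le w_i/48$. This part depends on the distribution of $b$, but not on its realization. By Lemma 3.4 and Markov's inequality, $Q$ is expensive with probability at most $1/48$. By Lemma 3.6, agent $i$ attains $Q$ with probability at least $1/4$.

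Condition on a profile $b$ under which she attains $Q$. The sets $X_{i,k}\cap R_d$ arising from the four choices of $(k,d)$ partition $X_i(b)$. So with probability at least $1/4$, the chosen one is worth at least $v_i(X_i(b))/4$. In that event, Lemma 2.1 gives
$$V_i'\ge\frac{v_i(X_i(b))}{4K}-\mathrm{top}_i(X_i(b))\ge\tau_i(Q)\ge\frac{o_i}{8Kq_i}-\frac54a_i.$$
This implies $\max\{a_i,V_i'\}\ge o_i/(18Kq_i)$.

Thus $\ell_i(V')\le\log(18Kq_i)$ with probability at least $1/16$. Also, $\ell_i(V')\le\ell_i(V)$ always. Hence
$$\mathbb E[\ell_i(V')]\le\tfrac{15}{16}\ell_i(V)+\tfrac1{16}\log(18Kq_i).$$
Sum these inequalities with weights $w_i$. Concavity of the logarithm, (4), and $18\cdot97<2^{11}$ give (3). ∎

### 3.4 Proof of Theorem 3.1

Let $T=\lceil\log m\rceil$. Start from the $2^T$-state $(\pi^T,B^T,V^T)$ with empty reserves, zero floors, and a matching that maximizes $W_0$. For $t=T-1,\dots,0$, run Algorithm 1 with $K=2^t$ to obtain $(\pi^t,B^t,V^t)$. Return $A_i=B_i^0\cup\{\pi^0(i)\}$.

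The singleton values take $nm\beta$ bits, and each stage takes $O(nm^2\log m+n\beta)$ bits. This gives the communication bound. Since $v_i(B_i^0)\ge V_i^0$, we have $\log\mathrm{NSW}(A)\ge W_{V^0}(\pi^0)$.

Let $D_t=\ell(V^t)$ if $\Psi(V^t)<\log\mathrm{OPT}$, and let $D_t=0$ otherwise. By (1),
$$\log\mathrm{OPT}-\Psi(V^t)\le D_t.\tag{5}$$

If $\Psi(V^{t+1})\ge\log\mathrm{OPT}$, then $D_t=0$, because floors never decrease. Otherwise, (1) gives $G(V^{t+1})\le\ell(V^{t+1})=D_{t+1}$. We apply (3) together with the inequality $\log(1+x)\le x/16+4$, valid for $x\ge0$. Combining the two cases,
$$\mathbb E[D_t]\le\frac{241}{256}\,\mathbb E[D_{t+1}]+\frac{t+15}{16}.$$
Since $D_T\le T$, downward induction gives $\mathbb E[D_t]\le\frac{16}{15}t+34$.

Finally, let $\Delta_t=\log\mathrm{OPT}-\mathbb E[W_{V^t}(\pi^t)]$. By (2) and (5),
$$\Delta_t\le\tfrac12\big(\Delta_{t+1}+\mathbb E[D_{t+1}]+1\big).$$
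Since $\Delta_T\le T$, a second downward induction gives $\Delta_t\le\frac{16}{15}t+38$. In particular, $\Delta_0\le38$. ∎

## 4 Hardness for Max-Min and Negative Power Means

**Theorem 4.1.** *For every $p\in[-\infty,0)$ there is $\delta>0$ such that the following holds for all sufficiently large $n$ and all $\alpha\in[2,n^\delta]$. Every randomized $\alpha$-approximation protocol for $p$-mean welfare with $n$ XOS agents of equal weight uses at least*
$$\alpha^{\,\delta\, n^{\delta/\log\alpha}}$$
*bits. This holds with $m\le n^2$ items and values of $O_p(\log n)$ bits.*

For constant $\alpha$, the bound is $2^{n^{\Omega(1)}}$. For $\alpha=n^\eta$, it equals $n^{\delta\eta2^{\delta/\eta}}$, whose exponent tends to infinity as $\eta\to0$. This gives Main Theorem 2.

### 4.1 Hiding a Set of Agents

Fix integers $r\ge1$ and $h\ge24$. A *letter* is a pair $(u,\xi)\in[h]\times\{0,1\}$. A *word* is a sequence of $2r$ letters. A *pattern* is a sequence of length $2r$ with letters in $r$ positions and stars in the other $r$. There are $(2h)^{2r}$ words and at most $(8h)^r$ patterns.

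A *label* is a matrix $z\in\{0,1\}^{[2r]\times[h]}$. The letter $(u,\xi)$ in position $l$ *agrees* with $z$ if $z_{l,u}=\xi$. In each position, exactly $h$ letters agree with $z$. Let $C_z$ be the set of patterns whose letters all agree with $z$. Its size is
$$C=\binom{2r}{r}h^r\ge\frac{4^rh^r}{2r+1}.$$

For $c\in C_z$, let $A_c(z)$ be the set of the $h^r$ words obtained from $c$ by replacing every star with a letter that *disagrees* with $z$. For fixed $z$, these sets are pairwise disjoint, because starring the disagreeing letters of a word in $A_c(z)$ recovers $c$.

Two labels are *far* if, for every set $I$ of $r$ positions, they differ in at least $rh/4$ entries of $I\times[h]$.

**Lemma 4.2** (Many Labels). *There is a set $\mathcal Z$ of at least $e^{rh/16}$ pairwise far labels.*

*Proof.* By Hoeffding's inequality and a union bound over $I$, the fraction of labels that are not far from a given label is at most $4^re^{-rh/8}$. Since $h\ge24$, this is at most $e^{-rh/16}$. Choose the labels greedily. ∎

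Let $E_z$ be the set of words in which at least $9r/8$ letters agree with $z$.

**Lemma 4.3** (Wrong Labels Crowd Together). *We have $|E_z|\le(2r+1)e^{-r/64}\,Ch^r$. Moreover, if $z,\tilde z$ are far and $c\in C_z\cap C_{\tilde z}$, then*
$$|A_c(\tilde z)\setminus E_z|\le e^{-r/32}h^r.$$

*Proof.* In a uniformly random word, the number of letters that agree with $z$ is binomial with parameters $2r$ and $1/2$. Hoeffding's inequality gives $|E_z|\le e^{-r/64}(2h)^{2r}$. The first claim follows from the lower bound on $C$.

Now take a uniformly random word of $A_c(\tilde z)$. The $r$ letters of $c$ agree with $z$. Each star position $l$ independently receives the letter $(u,1-\tilde z_{l,u})$ for a uniformly random $u$. This letter agrees with $z$ exactly when $z_{l,u}\ne\tilde z_{l,u}$. Since the labels are far, the expected number of such agreements is at least $r/4$. By Hoeffding's inequality, there are fewer than $r/8$ of them with probability at most $e^{-r/32}$. ∎

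**The Instance.** There is one *leader*, and one agent for each pattern $c$. The items are the words, together with a private item $g_c$ for each pattern. Given $\mathcal X,\mathcal Y\subseteq\mathcal Z$ and scaling factors $\gamma,H\ge1$, the leader's valuation is
$$v_0(S)=\max_{z\in\mathcal X}\frac{|\{c\in C_z:g_c\in S\}|}{C},$$
and the valuation of agent $c$ is
$$v_c(S)=\gamma\cdot\max\Big\{H\cdot\mathbf 1[g_c\in S],\ \max_{z\in\mathcal Y:\,c\in C_z}\frac{|S\cap A_c(z)|}{h^r}\Big\}.$$
An empty maximum is zero. To reach exactly $n$ agents, we add dummy agents. Each values only a new private item, at $\gamma H$. All these valuations are XOS.

**Lemma 4.4** (The Intersecting Case). *If $\mathcal X\cap\mathcal Y\ne\emptyset$, some allocation gives value $1$ to the leader, value $\gamma$ to $C$ agents, and value $\gamma H$ to everyone else.*

*Proof.* Take $z\in\mathcal X\cap\mathcal Y$. Give the leader $\{g_c:c\in C_z\}$, and give each $c\in C_z$ the set $A_c(z)$. Every other agent keeps her private item. ∎

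Let $\varepsilon=(2r+2)e^{-r/64}$.

**Lemma 4.5** (The Disjoint Case). *Suppose $\mathcal X\cap\mathcal Y=\emptyset$. If an allocation gives the leader value $x>0$, then there are $xC$ other agents whose average value is at most $\gamma\varepsilon/x$.*

*Proof.* Let $z\in\mathcal X$ attain the leader's value. Let $D$ be the set of $c\in C_z$ whose private item the leader holds, so that $|D|=xC$. Every label in $\mathcal Y$ is far from $z$. By Lemma 4.3, the bundle $S_c$ of each $c\in D$ satisfies
$$\frac{v_c(S_c)}\gamma\le e^{-r/32}+\frac{|S_c\cap E_z|}{h^r}.$$
The bundles are disjoint, so
$$\sum_{c\in D}\frac{v_c(S_c)}{\gamma}\le Ce^{-r/32}+\frac{|E_z|}{h^r}\le\varepsilon C.\qquad∎$$

### 4.2 Proof of Theorem 4.1

We first bound the ratio between the optimal welfare in the intersecting case and in the disjoint case. Allocations in which some agent has value zero have welfare zero and can be ignored.

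**The Gap for $p=-\infty$.** Take $\gamma=H=1$. In the intersecting case, the optimum is at least $1$. In the disjoint case, every allocation has welfare at most $\min\{x,\varepsilon/x\}\le\sqrt\varepsilon$. The ratio is at least $\varepsilon^{-1/2}$.

**The Gap for $p=-q$ with $0<q<\infty$.** Take $\gamma=C^{1/q}$ and $H=n^{1/q}$. The welfare is $(\Phi/n)^{-1/q}$, where $\Phi=\sum_iv_i(A_i)^{-q}$. The allocation of Lemma 4.4 has $\Phi\le3$. In the disjoint case, Lemma 4.5 and the convexity of $y\mapsto y^{-q}$ give
$$\Phi\ge x^{-q}+xC\,(\gamma\varepsilon/x)^{-q}=x^{-q}+x^{1+q}\varepsilon^{-q}\ge\varepsilon^{-q^2/(1+2q)}.$$
For the last step, use the first term if $x\le\varepsilon^{q/(1+2q)}$, and the second term otherwise. The ratio is therefore at least $3^{-1/q}\varepsilon^{-q/(1+2q)}$.

To make the values integral, round $\gamma$ and $H$ up and multiply all valuations by $Ch^r$. This changes the ratio by a factor of at most $4$.

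**Parameters.** Let $r=\lceil\kappa\log\alpha\rceil$. Since $\varepsilon$ decays exponentially in $r$, we can choose a constant $\kappa=\kappa(p)\ge1$ so that the ratio exceeds $\alpha$ for every $\alpha\ge2$. Let $h=\lfloor n^{1/r}/9\rfloor$ and $\delta=1/(200\kappa)$.

For $\alpha\le n^\delta$ we have $r\le2\kappa\log\alpha\le(\log n)/100$. Hence $h\ge24$ and $h\ge n^{1/r}/10$. Before padding, there are at most $1+(8h)^r\le n$ agents. There are at most $(2h)^{2r}+n\le n^2$ items, and all values have $O_p(\log n)$ bits.

**The Reduction.** Alice holds $\mathcal X$ and plays the leader. Bob holds $\mathcal Y$ and plays all other agents. They run the $\alpha$-approximation protocol, and Alice then sends the leader's value. Bob now knows the welfare of the output. Since the ratio exceeds $\alpha$, he can decide with probability at least $2/3$ whether $\mathcal X$ and $\mathcal Y$ intersect.

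By Lemmas 2.4 and 4.2, the protocol uses at least
$$\Omega\big(e^{rn^{1/r}/160}\big)-O_p(\log n)$$
bits. Since $rn^{1/r}\ge\ln n$, this is at least $e^{rn^{1/r}/200}$ for large $n$. Finally, $\ln\alpha\le r\le2\kappa\log\alpha$ gives
$$e^{rn^{1/r}/200}\ge\alpha^{\,\delta\,n^{\delta/\log\alpha}}.\qquad∎$$
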